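\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rems}[subsection]{Remarks}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\kbar}{{\overline{k}}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Tb}{\overline{T}}
\newcommand{\Xb}{\overline{\XX}}
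\newcommand{\Ht}{\widetilde{H}}
\newcommand{\rt}{\tilde r}
\DeclareMathOperator{\rk}{Rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\en}{End}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Uniform bounds in Kummer towers]{Uniform bounds for
Mordell-Weil ranks in Kummer towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ulmer's rank formula expresses the Mordell-Weil rank over
$\kbar(t^{1/d})$ of the Jacobian of a curve $f(x)=tg(y)$ in terms of
homomorphisms between Jacobians whose dimensions grow with $d$. We show
that over number fields $d$ may be replaced in this formula by
$\gcd(d,M)$, where $M$ depends only on the degree of the field and on
the genera and degrees of the data. This follows from a uniform
boundedness theorem for arbitrary abelian varieties over $k(t)$: the
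level at which the rank stabilizes is bounded in terms of the
dimension, the number of bad places, and $[k:\Q]$.
\end{abstract}
\maketitle

\section{Introduction}
Let $f$ and $g$ be rational functions on curves $\CC$ and $\DD$ over a
field $k$, and let $J$ be the Jacobian of the curve $f-tg=0$ over
$K=k(t)$. Building on a construction of Berger \cite{Be08}, Ulmer
\cite[Thm.~6.4]{U} proved that the Mordell-Weil rank of $J$ over
$K_d=\kbar(t^{1/d})$ is
$$\rk\Hom(J_{\CC_d},J_{\DD_d})^{\mu_d}-c_1(d)+c_2(d).$$
Here $\CC_d$ and $\DD_d$ are the covers $z^d=f$ and $w^d=g$, the term
$c_1$ is linear in $d$, and $c_2$ is periodic. The first term is not
evaluated, and it poses a new problem for each $d$. It also jumps on
dense sets of data, and Ulmer asked, for a particular family, whether
jumps can occur at arbitrarily large $d$ \cite[9.6(3)]{U}.

In characteristic zero, ranks were bounded in various special towers
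by Ellenberg \cite{El}, Ulmer and Zarhin \cite{UZ}, Berger \cite{Be11},
and others. Dolce and Tropeano \cite{DT} recently proved that for
every abelian variety $A$ over $\C(t)$, all points in the Kummer tower
are defined at one finite level. That level depends on $A$.

Our purpose is to bound the level at which the rank stabilizes
uniformly, in the sense in which the theorems of Mazur and Merel bound
torsion. We prove (Theorem~\ref{thm:av}) that for every $N$ there is an
integer $M$ with the following property. If $k$ is a number field of
degree at most $N$, and $A$ is an abelian variety over $k(t)$ of
dimension at most $N$ with at most $N$ bad places over $\kbar$, then
$$\rk MW(A/K_d)=\rk MW(A/K_{\gcd(d,M)})\qquad\text{for all }d.$$
There is no condition on the height of the coefficients of $A$, on
their reduction modulo any prime, or on $d$. There is a similar
statement over each finitely generated field. It follows
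(Theorem~\ref{thm:main}) that the $\Hom$ term in Ulmer's formula is
$c_1(d)$ plus a function of $\gcd(d,M)$, with one $M$ for all data of
bounded genus and degree. This answers his question for parameters of
bounded degree over $\Q$. We have not been able to remove the
dependence on the degree of $k$.

The proof is $p$-adic. A point over $K_d$ has a cohomology class for
each rational number $\alpha$ with denominator $d$. This class
satisfies a linear condition which depends on the integer part of
$\alpha$, while Frobenius relates the classes at $\alpha$ and $q\alpha$
in a way which varies $p$-adically with $\alpha$. The independence of
the real and $p$-adic topologies then forces too many conditions on one
class. The descending chain of subspaces by which we exploit this is a
characteristic zero form of an argument used modulo $p$ in
\cite[\S4.3]{DT}. The main new difficulty is that $p$ has to be fixed
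in advance, so that the data may degenerate arbitrarily modulo $p$ and
$p$ may divide $d$. For $p\nmid d$ we use the analytic dependence of
Frobenius on exponents (Dwork's Boyarsky principle \cite{Dw}) near the
boundary of a parameter space. For $p\mid d$ we show that the
cohomology is carried by small discs, as happens for Fermat curves
\cite{CM}, and we prove a zero estimate for difference equations
modeled on the bounds of Dwork and Robba \cite{DR}.

The paper is organized as follows. Sections~\ref{s:coh} and
\ref{s:fam} set up the cohomology and reduce the problem to
Proposition~\ref{prop:key}. That proposition is proved in
Sections~\ref{s:tame} and \ref{s:wild}. The main theorems are deduced
in Section~\ref{s:main}, and the last section treats Ulmer's example.

\section{Twisted cohomology}\label{s:coh}

\subsection{Definitions}
All ground fields have characteristic zero. For an abelian variety $A$
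over $k(t)$, let $MW(A/K_d)$ be the quotient of $A(K_d)$ by the
$\kbar$-points of the $K_d/\kbar$-trace. This is a finitely generated
group with an action of $\mu_d$. We call $d$ a {\it new level\/} of
$A$ if a faithful character of $\mu_d$ occurs in
$MW(A/K_d)\otimes\C$. If all new levels divide $M$, then the ranks
over $K_d$ and $K_{\gcd(d,M)}$ agree for all $d$. New levels are
unchanged by isogeny and by extension of $k$, and the new levels of a
product are those of its factors.

Let $\iota$ be the involution $t\mapsto1/t$. We say that $A$ is {\it
normalized\/} if $A=A_1\times\iota^*A_1$, where $A_1$ has trace zero
and has unipotent monodromy at $0$ and $\infty$. The trace is then zero
over every $K_d$, because a non-trivial character of $\mu_d$ is not
unipotent at $0$. In the rest of this section $k=\C$ and $A$ is
normalized. The results are algebraic and so hold over $\C_p\cong\C$ as
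well.

\subsection{The spaces $H(\alpha)$}\label{ss:H}
Let $S\subset\Gm$ be a finite $\iota$-stable set such that $A$ extends
to an abelian scheme over $U=\Gm\setminus S$, and let $\XX\to U$ be the
dual abelian scheme. Let $V=H^1_{dR}(\XX/U)$, with connection $\nabla$,
Hodge subbundle $F$, and local system $\mathbb{V}$. Let $\Vb$ be the
logarithmic extension to $\P^1$ whose residues have eigenvalues in
$[0,1)$, let $\Fb\subset\Vb$ be the subbundle extending $F$, and put
$\theta=\nabla_{t\,d/dt}$. For $\alpha\notin\Z$ define
$$H(\alpha)=\Gamma(U,V)/(\theta+\alpha)\Gamma(U,V).$$
Multiplication by $t$ is an isomorphism $H(\alpha+1)\to H(\alpha)$. The
operator $\theta+\alpha$ is bijective on formal Laurent series sections
at $0$ and at $\infty$. Fix $n_1$ with $H^1(\Vb(n_1\infty))=0$.
Reduction of poles identifies $H(\alpha)$ with the cokernel of the
injective map
\begin{equation}\label{eq:pres}
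\theta+\alpha:H^0(\Vb(n_1\infty))\to H^0(\Vb(n_1\infty+S)).
\end{equation}
Its dimension $r$ is thus independent of $\alpha$.

Let $E=(\Vb/\Fb)^\vee$. For $\omega\in\Gamma(\Gm,E)$ and
$\eta\in\Gamma(\Gm,\Vb(S))$ put
$$\ell_\omega(\eta)=(\res_0+\res_\infty)
\bigl\langle(\theta+\alpha)^{-1}\eta,\omega\bigr\rangle\frac{dt}t,$$
with the inverse taken formally at each of the two points. By the
residue theorem $\ell_\omega$ is a linear form on $H(\alpha)$. For
$m\in\Z$, let $F_m(\alpha)$ be the common kernel of the $\ell_\omega$
with $\omega\in t^mH^0(E(-0))$, where $E(-0)$ denotes the sections
vanishing at $0$. Then $tF_{m+1}(\alpha+1)=F_m(\alpha)$.

Applying elementary divisors to \eqref{eq:pres} over $\C[\alpha]$, we
find sections $e_1,\dots,e_r$, polynomial in $\alpha$, which form a
basis of $H(\alpha)$ for all $\alpha\notin\Z$. In this basis,
multiplication by $t$ and its inverse are given by matrices
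$\Sigma(\alpha)^{\pm1}$ of rational functions with poles only at
integers, and $F_m(\alpha)$ is the kernel of a polynomial matrix
$\Lambda_m(\alpha)$. Call $\alpha$ {\it exceptional\/} if the matrix
obtained by stacking $\Lambda_0(\alpha),\dots,\Lambda_r(\alpha)$ has
less than its generic rank.

\begin{lemma}\label{lemma:shift}
If $\alpha\notin\Z$ and $\alpha-m$ is not exceptional, then
$$F_m(\alpha)\cap\dots\cap F_{m+r}(\alpha)=\bigcap_{j\in\Z}F_j(\alpha).$$
\end{lemma}

\begin{proof}
Multiplying by $t^m$, we may assume $m=0$. Over $\C(\alpha)$ there is a
semi-linear bijection $\sigma$ of $H(\alpha)$ with $\sigma
F_j=F_{j+1}$. The spaces $G_j=F_0\cap\dots\cap F_j$ decrease, so
$G_j=G_{j+1}\subset\sigma G_j$ for some $j\le r$. Then $G_j=\sigma
G_j$, and $G_j$ lies in every $F_i$. Thus the rows of each $\Lambda_i$
are combinations of those of $\Lambda_0,\dots,\Lambda_r$. By Cramer's
rule, the coefficients can be taken regular at any given
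non-exceptional $\alpha$.
\end{proof}

\subsection{Classes of points}\label{ss:classes}
Let $U_d\to U$ be the cover $u^d=t$. A point $P\in A(K_d)$ defines a
line bundle on $\XX\times_UU_d$ which is algebraically trivial on the
fibers. Its Chern class $\delta(P)$ lies in the subspace $H^1(U_d,V)$
of $H^2_{dR}$. If $\delta(P)=0$, then a non-zero multiple of $P$ has
trivial integral Chern class. By the Kummer sequence this multiple is
infinitely divisible in the finitely generated group $A(K_d)$, so $P$
is torsion. Since Chern classes are rational, $\delta$ is injective on
$A(K_d)\otimes\C$.

If $a$ is prime to $d>1$, we define $\eta_{a/d}\in H(a/d)$ by
$$\delta_a(P):=\sum_{\gamma\in\mu_d}\gamma^{-a}\delta(\gamma^*P)
=\Bigl[u^a\eta_{a/d}\frac{dt}t\Bigr].$$

\begin{prop}\label{prop:hodge}
Let $d>1$ be a new level of $A$. There is a point $P$, lying in the
part of $A(K_d)\otimes\Q$ where $\mu_d$ acts by faithful characters,
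such that for every $\alpha$ with denominator $d$:
\begin{enumerate}
\item $\eta_\alpha\in F_m(\alpha)$ if $m<\alpha<m+1$;
\item $\eta_\alpha\notin\bigcap_{j\in\Z}F_j(\alpha)$, and in particular
$\eta_\alpha\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $P_1\in A_1(K_d)$ generating a $\Q[\mu_d]$-module isomorphic to
the field $\Q(\mu_d)$, and let $P=(P_1,\iota^*P_1)$, where
$\iota(u)=1/u$. Then $\delta_a(P_1)\ne0$ for all $a$ prime to $d$.

We use the following results of Zucker \cite[\S\S13--15]{Z}. On a curve
where the local monodromies are unipotent, the filtered logarithmic de
Rham complex of $V$ computes the cohomology of $\mathbb{V}$, its Hodge
spectral sequence degenerates, and the resulting filtration on $H^1$ is
the one induced from $H^2$ of the total space. We apply this on a
Galois cover of $U$ dominating $U_d$ and pass to eigenspaces.

For $m<\alpha<m+1$, the extension on which $\nabla+\alpha\,dt/t$ has
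exponents in $[0,1)$ is $t^{-m}\Vb(-\infty)$. A Chern class lies in the
first step of the Hodge filtration, so $\eta_\alpha$ maps to zero in
$H^1(\P^1,t^{-m}(\Vb/\Fb)(-\infty))$. The Serre dual of this group is
$t^mH^0(E(-0))\,dt/t$, and the pairing is given by $\ell_\omega$. This
proves (1). Degeneration and $H^0(U,\mathbb{V})=0$ also give
$H^0(\Vb/\Fb)=0$, so $E(-0)$ is generated by its global sections.

The proof of (2) is a variant of Manin's argument for his theorem of
the kernel \cite{Ma}. Suppose that $\eta$ represents $\eta_\alpha$,
with $\alpha=a/d$, and lies in every $F_j(\alpha)$. Then
$\ell_\omega(\eta)=0$ for all $\omega\in\Gamma(\Gm,E)$. The subspace
$\C[t,1/t]$ of $\C((t))\oplus\C((1/t))$ is its own annihilator for the
residue pairing. Hence the formal solution $\phi$ of
$(\theta+\alpha)\phi=\eta$ at $0$ is rational modulo $F$.

Over $\C(t)$, let $F^{(0)}=F$ and let $F^{(i+1)}$ be the kernel of the
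linear map $\theta:F^{(i)}\to V/F^{(i)}$. Suppose that $\phi$ differs
from a rational section by a formal section $\phi'$ of $F^{(i)}$. Then
the image of $\phi'$ under this linear map is rational, and so $\phi$
is rational modulo $F^{(i+1)}$. By induction, $\phi$ is rational modulo
the largest $\theta$-stable subspace $F^{(\infty)}$ of $F$. Thus $\eta$
has a rational primitive in $V/F^{(\infty)}$, and this primitive is
necessarily regular on $U$.

Let $\mathbb{F}\subset\mathbb{V}_1$ be the largest complex local
subsystem contained in the Hodge bundle for $A_1$. Looking at the two
factors of $A$, we have shown that $\delta_a(P_1)$ and
$\delta_{-a}(P_1)$ both come from $H^1(U_d,\mathbb{F})$. By complex
conjugation, $\delta_a(P_1)$ also comes from
$H^1(U_d,\overline{\mathbb{F}})$. But
$\mathbb{F}\cap\overline{\mathbb{F}}=0$ and $\mathbb{V}_1$ is
semisimple \cite[4.2.6]{De71}. Therefore $\delta_a(P_1)=0$, a
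contradiction.
\end{proof}

\section{Families}\label{s:fam}

\subsection{Fields of bounded local degree}
Fix an infinite set of primes $\PP$. We say that $k$ has {\it local
degree at most $N$\/} if for each $p\in\PP$ it embeds in an extension
of $\Q_p$ of degree at most $N$. A number field of degree at most $N$
has this property for any $\PP$. A finitely generated field has local
degree $1$ for a suitable $\PP$ \cite{Ca}. Passing to an extension of
degree $n$ multiplies the bound by at most $n$.

Our goal is to bound the new levels of all $A$ over $k(t)$ for which
the dimension, the number of bad places over $\kbar$, and the local
degree of $k$ are at most $N$.

\subsection{Reduction to one family}\label{ss:red}
By Zarhin's trick, $A'=(A\times A^\vee)^4$ is principally polarized.
The smooth projective curve $C\to\P^1_k$ of level 3 structures on $A'$
has bounded degree and genus. Its map to the minimal compactification
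of the moduli space has bounded degree, by the Arakelov inequality
\cite{Fa}. Embed $C$ by a fixed multiple of the pull-back of $\O(1)$.
Then $C$ and its two maps give a $k$-point of a Hilbert scheme $T$ of
finite type over $\Q$ which depends only on $N$. Weil restriction of
the universal abelian scheme gives an abelian scheme over an open
subset of $\P^1_T$, and its fiber at our point contains $A$.

It therefore suffices to show, for any such family and any $N$, that
the fibers $A_\tau$ at points $\tau$ over fields of local degree at
most $N$ have bounded new levels. By noetherian induction we may
replace $T$ by a dense open subset of a component. Increasing $N$, we
may also replace it by a finite cover. So we take $T$ smooth, affine,
and geometrically integral over a number field $k_0$, which we enlarge
as needed.

A substitution $t\mapsto t^n$ makes the monodromy at $0$ and $\infty$
unipotent, and it turns a new level $d$ into a new level $d/\gcd(d,n)$.
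Over the geometric generic point of $T$ we then split off the trace up
to isogeny and take the product with the pull-back by $\iota$. After
spreading out and shrinking $T$, the set $S$ is a disjoint union of
sections and every fiber is normalized. Shrinking further, the basis
$e_j$ and the matrices $\Sigma^{\pm1}$ and $\Lambda_m$ of
Subsection~\ref{ss:H} are defined over $\O(T)$ and specialize to those
of each fiber. In particular, their degrees in $\alpha$ and the number
of exceptional $\alpha$ are bounded independently of $\tau$.

\subsection{A compactification}\label{ss:comp}
Now let $\XX\to T$ be the total space of the dual family. We apply weak
semistable reduction \cite[Thms.~0.3 and 2.1]{AK}. After replacing $T$
again, it gives a smooth projective $\Tb\supset T$ with strict normal
crossings boundary and a proper, log smooth, saturated morphism
$\Xb\to\Tb$. The open set $\XX'\subset\Xb$ where the log structure is
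trivial has a birational morphism to $\XX$ over $T$.

Let $\Ht(\alpha)$ be the second cohomology over $T$ of the relative
logarithmic de Rham complex of $\Xb$ with differential
$d+\alpha\,dt/t$. If $\alpha$ is irrational or has large denominator,
this is the twisted de Rham cohomology of $\XX'/T$ \cite{De70}. (One
reduces to normal crossings by a log blow-up.) There is thus a
horizontal map $H(\alpha)\to\Ht(\alpha)$.

This map is injective for transcendental $\alpha$. Indeed, $H(\alpha)$
is a subspace of the twisted $H^2$ of $\XX_\tau$, and the kernel of
restriction to an open subset comes from the twisted $H^0$ of the
divisors removed. This $H^0$ vanishes if $t$ is non-constant on the
divisor. Otherwise the divisor is a fiber over the affine curve $U$,
and its class is zero.

Regarding $\alpha$ as a variable, the cohomology modules of our complex
are finitely generated over $\O(T)[\alpha]$. They carry Gauss-Manin
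connections along $T$, so over the generic point of $T$ their torsion
is supported at constant values of $\alpha$. The same holds for the
cokernel of $H\to\Ht$. We shrink $T$ and pull $\Xb$ back to a new
$\Tb$. Then there is a non-zero $h\in\Q[\alpha]$ such that all these
modules are free over $\O(T)[\alpha,1/h]$. Let $\rt$ be the rank of
$\Ht$. For $\alpha\notin\Z$ with $h(\alpha)\ne0$, the subspace
$F_m(\alpha)\subset\Ht(\alpha)$ is the kernel of a matrix
$\widetilde\Lambda_m$ over $\O(T)[\alpha]$.

The connection on $\Ht(\alpha)$ is regular, and its exponents along the
boundary of $\Tb$ lie in $\Q\alpha+\Q$. This follows from the usual
proof of the monodromy theorem \cite{Kz}: over a transversal curve, a
component of multiplicity $n$ in a normal crossings fiber, along which
$t$ has order $b$, contributes exponents in $(b\alpha+\Z)/n$. We fix
$n_0$ such that, after extracting $n_0$-th roots of local equations for
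the boundary, the exponents are integer multiples of $\alpha$ modulo
$\Z$. We also fix $b_0\ge1$ which is at least $2\dim T$ times the
absolute value of each of these integers.

\subsection{The prime $p$}\label{ss:p}
There is an even integer $e$ such that, for all large $p$, every
extension of $\Q_p$ of degree at most $Nn_0^{\dim T}$ is contained in
$$L=\Q_q(\pi),\qquad q=p^e,\quad\pi^e=p,$$
where $\Q_q$ is unramified of degree $e$. Fix a large $p\in\PP$. We
require that the objects of Subsection~\ref{ss:comp} have good
reduction above $p$, and we will impose finitely many lower bounds on
$p$. From now on $\tau$ is a point of $T$ over an extension of $\Q_p$
of degree at most $N$, and $A=A_\tau$. ``Bounded'' means bounded
independently of $\tau$ and $d$.

Choose compatible powers $\pi^x$ for $x\in\Z_{(p)}$. Since $e$ is even,
$L(\pi^{1/(p-1)})$ contains $\mu_p$. So the extension of $L$ generated
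by the $\pi^x$ and $\mu_{p^\infty}$ is totally ramified. Hence there is
a continuous automorphism $w$ of $\C_p$ which fixes this extension and
raises roots of unity of order prime to $p$ to the $q$-th power.

Write $d=p^nQ$ with $p\nmid Q$. Put $\beta=p^{-n}$ if $n>0$ and
$\beta=0$ if $n=0$. Call $x\in\Q$ {\it primitive\/} if its denominator
is $Q$. For such $x$, the numbers
$$\alpha_i=\beta+q^ix\qquad(i\ge0)$$
have denominator $d$. To avoid small denominators, we will keep $x$ in
the compact set
$$Z=\{x\in\Z_p : |j+bx|>p^{-j}\text{ for all integers }j\ge1
\text{ and }0\neq b\in[-b_0,b_0]\}.$$

\begin{lemma}\label{lemma:count}
Let $B\subset\Z_p$ be a ball meeting $Z$. Then $Z\cap B$ has positive
measure. The number of primitive $x\in Z\cap B$ in a real interval
$I\subset[0,2]$ of fixed positive length tends to infinity with $Q$,
uniformly in $I$.
\end{lemma}

\begin{proof}
The complement of $Z$ is a union of balls, at most $2b_0$ of each
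radius $p^{-j}$. None contains $B$, so they cover a proportion at most
$2b_0/(p-1)\le1/2$ of $B$. If $Q>b_0$ and $x\in I$ is primitive, then
$Q(j+bx)$ is a non-zero integer of size $O(jQ)$. So only the balls with
$j=O(\log Q)$ can contain $x$. By inclusion-exclusion, a ball of
measure $\mu$ contains $\mu\varphi(Q)\,\mathrm{length}(I)+O(Q^{1/2})$
primitive points of $I$. The lemma follows.
\end{proof}

\subsection{Controlled sets of functions}
Let $Z_0$ be a non-empty intersection of $Z$ with a ball. We call a set
$\FF$ of functions $Z_0\to\C_p$ {\it controlled\/} if it has the
following property. For every ball $B$ meeting $Z_0$ there are finitely
many balls $B'\subset B$ meeting $Z_0$ such that each $f\in\FF$ has
constant absolute value, possibly zero, on one of the sets $Z_0\cap
B'$.

The next two sections prove the following.

\begin{prop}\label{prop:key}
There are an integer $i_0\ge0$, a set $Z_0$ as above, and a controlled
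set $\FF$, all independent of $\tau$ and $d$, with the following
property. Let $d$ be a new level of $A_\tau$ with $Q$ sufficiently
large, and let $P$ be as in Proposition~\ref{prop:hodge}. Then for
primitive $x\in Z_0$ there are a non-zero vector $v(x)$, of a length at
most $\rt$ independent of $x$, and matrices $\Xi_{i,m}(x)$, for $i_0\le
i\le i_0+\rt$ and $0\le m<2q^{\rt}$, such that:
\begin{enumerate}
\item $\Xi_{i,m}(x)v(x)=0$ if and only if $\eta_{\alpha_i}\in
F_m(\alpha_i)$;
\item every minor of a matrix obtained by stacking some of the
$\Xi_{i,m}(x)$ is a sum of a bounded number of terms $\pi^{sx}f_s(x)$,
with distinct integers $s$ and with $f_s\in\FF$.
\end{enumerate}
\end{prop}

\section{Levels prime to $p$}\label{s:tame}

\subsection{Coordinates}
In this section $d=Q$ and $\alpha_i=q^ix$. There are finitely many
embeddings $k_0\to\Q_q$ and finitely many points of
$\Tb(\mathbb{F}_q)$. The choices below can be made for all of them at
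once, so we assume that $\tau$ reduces to a given point. The completed
local ring there is $\Z_q[[z_1,\dots,z_l]]$, where $z_1,\dots,z_c$ are
equations, defined over $k_0$, for the boundary components through the
point. We replace $z_1,\dots,z_c$ by their $n_0$-th roots without
changing notation. Then $\tau$ comes from a point $z\in(\pi\O_L)^l$,
and we write
$$z_j=\omega_j\pi^{n_j}g_j\qquad(j\le c),$$
with $\omega_j\in\mu_{q-1}$, $n_j\ge1$, and $g_j\in1+\pi\O_L$. The
integers $n_j$ are not bounded.

A function of $(x,z)$ will be called {\it regular for radius $\rho$\/}
if its product with some power of $z_1\cdots z_c$ is a continuous map
from $Z_0$ to the Tate algebra over $\Q_q$ of the polydisc
$|z|\le\rho$.

\subsection{Horizontal sections}
Over $\Q_q(\alpha)$, the connection $\Ht(\alpha)$ has a locally free
logarithmic extension whose exponents are integer multiples of $\alpha$
\cite[II.5]{De70}. Choose a basis of it near $z=0$. Choose a non-zero
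$x^*\in Z$ at which this basis specializes and such that
$h(q^ix^*)\ne0$ for all $i\ge0$. This is possible because $Z$ is
uncountable. Let $Z_0$ be the intersection of $Z$ with a small ball
about $x^*$.

For $x\in Z_0$, the residues $\Omega_1,\dots,\Omega_c$ of $\Ht(x)$ at
$z=0$ commute. Their semisimple parts are $x\Theta_j$, where the
$\Theta_j$ have integer eigenvalues and joint spectral projectors
continuous in $x$. Let $\Omega+A_1+A_2+\cdots$ be the matrix of the
connection along the Euler field $\sum z_j\partial/\partial z_j$, split
into homogeneous terms, so that $\Omega=\sum\Omega_j$. Put $Y_0=1$ and
solve
$$(j+\ad\Omega)Y_j=-\sum_{i<j}A_{j-i}Y_i.$$
The eigenvalues of $j+\ad\Omega$ are of the form $j+bx$ with integers
$b\in[-b_0,b_0]$. By the definition of $Z$,
$$\prod_{j\le J}|j+bx|\ge p^{-J}p^{-J/(p-1)}.$$
To see this, let $j_0$ give the smallest factor, and bound each other
factor below by $|j-j_0|$. Hence $\sum Y_j$ converges on a small
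polydisc, uniformly for $x\in Z_0$.

In the basis given by $\sum Y_j$, the Euler field acts by the constant
matrix $\Omega$. Integrability and the invertibility of $j+\ad\Omega$
then show that the whole connection is $d+\sum\Omega_j\,dz_j/z_j$.
Returning to the global basis of $\Ht$, we obtain a fundamental matrix
of horizontal sections
\begin{equation}\label{eq:fund}
Y(x,z)\,z_1^{-\Omega_1}\cdots z_c^{-\Omega_c},
\end{equation}
with $Y$ regular for some radius $\rho_0>0$. Choose $i_0$ with
$|\pi|^{q^{i_0}}\le\rho_0$. Shrink the ball about $x^*$ so that the
polynomials $h(q^ix)$, $i\le i_0+\rt$, have no zero in the
corresponding disc of $\C_p$.

\subsection{Frobenius}
Write the ball as $x=x^*+p^{a}\xi$ with $a\ge1$, and let $R$ be the
$p$-adic completion of $\Z_q[[z]][\xi]$. On the reduction of $\Xb_R$
modulo $p$ there is a log crystal $t^x$ of rank one. On a divided power
thickening, each local lift $\tilde t$ of $t$ gives a generator $\tilde
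t^{\,x}$, and replacing $\tilde t$ by $(1+\epsilon)\tilde t$ multiplies
the generator by $(1+\epsilon)^x$. The cohomology of this crystal is
computed by the logarithmic de Rham complex with differential
$d+x\,dt/t$ \cite[6.4]{Ka}.

The $q^i$-power Frobenius, extended by the identity on $\xi$, pulls
$t^x$ back to $t^{q^ix}$. It lifts on the base to $z_j\mapsto
z_j^{q^i}$. So it induces a map
$$\Phi_i(x,z):\Ht(x)_{z^{q^i}}\to\Ht(q^ix)_z$$
whose matrix has entries in $R[1/pz_1\cdots z_c]$. For $i_0\le i\le
i_0+\rt$, the product $\Phi_i(x,z)Y(x,z^{q^i})$ is regular for radius
$|\pi|$.

\begin{lemma}\label{lemma:crys}
For each primitive $x\in Z_0$ there is a non-zero vector $v(x)$ such
that, for $i_0\le i\le i_0+\rt$,
$$q^i\eta_{\alpha_i}=\Phi_i(x,z)\,Y(x,z^{q^i})
\exp\Bigl(-q^i\sum_j\Omega_j\log g_j\Bigr)\,
\pi^{-q^ix\sum_jn_j\Theta_j}\;w^iv(x).$$
\end{lemma}

\begin{proof}
By Subsection~\ref{ss:classes}, the faithful part of $A(K_d)\otimes\Q$
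has dimension at most $r$ over $\Q(\mu_d)$. Wild inertia acts linearly
on it through a finite $p$-group. This group is trivial, since $p\nmid
d$ and $p-1>r$. Replacing $P$ by a multiple, we may therefore assume
that it is defined over the fraction field of $\O'=W[y_0]$. Here
$W=W(\overline{\mathbb{F}}_p)$, $y_0=\pi^{1/e'}$, and $e'$ is a multiple
of $d$ prime to $p$.

Choose polynomials $g_j(y)\in1+y^{e'}\Z_q[y^{e'}]$ with $g_j(y_0)=g_j$,
and put $z_j(y)=\omega_jy^{e'n_j}g_j(y)$ for $j\le c$. For $j>c$ choose
$z_j(y)\in y^{e'}\Z_q[y^{e'}]$ with $z_j(y_0)=z_j$. Pull $\Xb$ back to
$W[[y]]$ along $z(y)$, take the Kummer cover $u^d=t$, and resolve by a
log blow-up \cite{Ni}. We obtain $\YY$, proper and log smooth over
$W[[y]]$, such that $\YY$ and $\YY_{\O'}$ are regular. After $py$ is
inverted, its logarithmic de Rham cohomology is that of its open part.
For $a$ prime to $d$, the eigenspace of $H^2$ belonging to $u^a$ is
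$\Ht(a/d)$.

The line bundle defined by $P$ extends to $\YY_{\O'}$. Take its log
crystalline Chern class relative to the divided power envelope of
$W[[y]]\to\O'$. The crystalline cohomology over this envelope is the
base change of the logarithmic de Rham cohomology of $\YY$
(\cite[6.4]{Ka}, \cite[\S2]{HK}), and elements of the envelope converge
for $|y|\le|y_0|$. So the Chern class gives a section $\kappa$ of $H^2$
on this disc, meromorphic at $0$, whose value at $y_0$ is $\delta(P)$.
It is horizontal, since it comes from absolute crystalline cohomology.
The $q^i$-power Frobenius, lifted by $y\mapsto y^{q^i}$ and by $w^i$ on
$W$, multiplies $\kappa$ by $q^i$.

On the eigenspaces this Frobenius agrees with the one constructed above
for $t^{a/d}$. Indeed, multiplication by $u^a$ embeds the pull-back of
the crystal $t^{a/d}$ in $\O(D)$ for a large boundary divisor $D$,
compatibly with Frobenius, and $\O\to\O(D)$ is an isomorphism on
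cohomology once $py$ is inverted. Allowing for the two different lifts
of Frobenius, the map is therefore parallel transport from $z(y^{q^i})$
to $z(y)^{q^i}$, followed by $\Phi_i(a/d,z(y))$.

Let $x=a/d$. The corresponding component of $d\cdot\kappa$ is a
horizontal Laurent series in $y$. By \eqref{eq:fund}, near $y=0$ it
equals
$$Y(x,z(y))\exp\Bigl(-\sum\Omega_j\log g_j(y)\Bigr)\,
y^{-e'x\sum n_j\Theta_j}\,v(x)$$
for a constant vector $v(x)$. Substitute $y^{q^i}$ for $y$ and apply
$w^i$ to the coefficients. By \eqref{eq:fund} again, parallel transport
replaces $z(y^{q^i})$ by $z(y)^{q^i}$ and $g_j(y^{q^i})$ by
$g_j(y)^{q^i}$. Applying $\Phi_i$ gives a formula for the component of
$q^id\cdot\kappa$ belonging to $q^ix$. For $i\ge i_0$ both sides
converge for $0<|y|\le|y_0|$, and setting $y=y_0$ gives the lemma. The
vector $v(x)$ is non-zero because $\eta_{\alpha_i}\ne0$.
\end{proof}

The following is a $p$-adic version of the familiar use of the Bautin
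ideal.

\begin{lemma}\label{lemma:bautin}
Let $f$ be a continuous map from $Z_0$ to the Tate algebra of a closed
polydisc over $L$. As $\zeta$ runs through the polydisc, the functions
$x\mapsto f(x)(\zeta)$ form a controlled set.
\end{lemma}

\begin{proof}
Given $B$, the ideal generated by the $f(x)$ with $x\in Z_0\cap B$ is
generated by finitely many of them, say $f(x_1),\dots,f(x_J)$. The
ideal is closed. By the open mapping theorem, for $x\in Z_0$ in a small
enough ball about $x_j$ we have $f(x)-f(x_j)=\sum\epsilon_if(x_i)$ with
$\|\epsilon_i\|<1$. Given $\zeta$, choose $j$ with $|f(x_j)(\zeta)|$
maximal. Then $|f(x)(\zeta)|$ is constant on the ball about $x_j$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key} for $p\nmid d$}
Let $\Xi_{i,m}(x)$ be the product of $\widetilde\Lambda_m(q^ix)$ with
the matrix applied to $w^iv(x)$ in Lemma~\ref{lemma:crys}. We multiply
it by a fixed power of $z_1\cdots z_c$ to clear poles. Its entries are
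fixed by $w$, and this gives (1).

Expand the power of $\pi$ by means of the spectral projectors of the
$\Theta_j$. Each minor becomes a sum of terms $\pi^{sx}f(x)(\zeta)$,
where $\zeta=(z,\log g_1,\dots,\log g_c)$ lies in the polydisc of
radius $|\pi|$. The maps $f$ are as in Lemma~\ref{lemma:bautin} and
come from a finite list independent of $\tau$ and $d$. Only $\zeta$ and
the integers $s$ depend on $\tau$. Collecting terms with equal $s$
replaces the list by the finite list of its subsums. This gives (2).
\qed

\section{Levels divisible by $p$}\label{s:wild}

\subsection{Discs}
In this section $\beta=p^{-n}$ with $n\ge1$, and we work over $\C_p$.
We keep $i_0$ and $Z_0$ from the last section. Fix $\epsilon\in p^\Q$
with $1/40<\epsilon<1/20$. We assume that $p>40$ and $|\pi|<\epsilon$.
For $s\in S$, let $D_s$ be the disc $|t-s|\le\epsilon|s|$. Two such
discs are equal or disjoint.

The exponents of $\Vb$ at a point of $S$ are rational and lie in
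$[0,1)$. So on a sufficiently small closed disc about that point, $\Vb$
has a basis in which $\nabla+\beta\,dt/t$ is $d+\res\cdot dz/z$, for a
local coordinate $z$ \cite[Thm.~13.2.2]{Ke}. Let $Y_s$ be $D_s$ with
the corresponding small open discs removed. De Rham cohomology of
affinoids will always be overconvergent.

\begin{lemma}\label{lemma:loc}
The restriction $H(\beta)\to\bigoplus_sH^1(Y_s,V,\theta+\beta)$ is
injective.
\end{lemma}

\begin{proof}
Let $\KK$ be the completion of $\C_p(t)$ for the Gauss norm of $D_s$.
We claim that $V\otimes\KK$ has a norm for which $\theta$ has operator
norm at most $1/\epsilon$.

The variety $(A\times A^\vee)^4$ acquires a level 3 structure over a
Galois extension $\KK'$ whose degree is prime to $p$, since $p$ is
large. The value group of $\KK$ is divisible, so $\KK'/\KK$ is
unramified. Hence $|\theta y|\le|y|/\epsilon$ for all $y\in\KK'$. The
moduli space has a smooth proper toroidal compactification over
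$\Z[1/3,\mu_3]$, and $H^1_{dR}$ extends to a vector bundle with
logarithmic connection on it \cite[Chs.~IV and VI]{FC}. Our
$\KK'$-point extends to the valuation ring. Pulling back, we get a
lattice stable under $\theta$ times a scalar of absolute value
$\epsilon$. This proves the claim. Note that $1/\epsilon<|\beta|$.

Let $X$ be $\P^1$ minus the open discs $|t-s|<\epsilon|s|$. It is an
affinoid whose Shilov boundary consists of the Gauss points of the
$D_s$. Let $\eta\in H^0(\Vb(n_1\infty+S))$. By the claim and the
maximum principle, $\sum_j(-\theta)^j\eta/\beta^{j+1}$ converges in
$\Gamma(X,\Vb(n_1\infty))$. Its sum solves $(\theta+\beta)\phi=\eta$.

Suppose that this equation also has a solution on each $Y_s$. On the
boundary of a small disc, the Laurent expansion of the solution has no
negative terms, because $\res-j$ is invertible for $j\ge1$. So the
solution extends to a section of $\Vb$ on $D_s$. The claim shows that
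$\theta+\beta$ is injective on $X\cap D_s$, so the solutions glue. By
GAGA, $\eta$ is in the image of \eqref{eq:pres}.
\end{proof}

\subsection{Local covers}
Each $s\in S$ lies in $L$. Choose $\omega_s\in\mu_{q-1}$ and $n_s\in\Z$
with $s/(\omega_s\pi^{n_s})\equiv1\pmod\pi$, and put
$t_s=t/(\omega_s\pi^{n_s})$. Then $|t_s-1|\le\epsilon$ on $D_s$. So
$t_s^x=\exp(x\log t_s)$ converges for $|x|\le9$ on a slightly larger
disc. Choose a root of unity $\vartheta_s$ of order prime to $p$ with
$\vartheta_s^Q=\omega_s$. The conditions
$$t\in Y_s,\qquad u^{p^n}=\vartheta_s\pi^{n_s/Q}t_s^{1/Q}$$
define an affinoid $Y'_s\subset U_d$, which is a $\mu_{p^n}$-torsor
over $Y_s$. Call a linear form on $H^1(Y'_s,V)$ {\it rational\/} if it
takes values in $\Q_p$ on $\delta(A(K_d))$.

\begin{lemma}\label{lemma:rat}
The space $H^1(Y'_s,V)$ is finite-dimensional, and its dual is spanned
by rational forms. Every linear form on it is continuous on the Banach
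space of sections of $V\,dt/t$ over a strict neighborhood of $Y'_s$.
\end{lemma}

\begin{proof}
We use the following theorem \cite[Thm.~1.1 and \S5]{CN}. The de Rham
cohomology of a smooth quasi-compact dagger variety over $\C_p$ is
finite-dimensional, and it is functorially isomorphic to
$H_{HK}\otimes\C_p$. Here $H_{HK}$ is a vector space over $\Q_p^{nr}$
with a functorial semi-linear Frobenius $\varphi$. We apply this to
$\XX\times_UY'_s$, whose $H^2$ contains $H^1(Y'_s,V)$ by the Leray
spectral sequence.

Finitely many algebraic line bundles can all be written as differences
of pull-backs of $\O(1)$ under maps to a single projective space. The
$H^2_{HK}$ of that space has a generator $y$ with $\varphi y=\mu y$ and
$\mu\ne0$. So up to one scalar in $\C_p^\times$, our Chern classes lie
in the subspace $\varphi=\mu$ of $H^2_{HK}$. Elements of this subspace
which are independent over $\Q_p$ are independent over $\Q_p^{nr}$, as
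one sees by applying $\varphi$ to a shortest relation. They are
therefore independent over $\C_p$. Extend a $\Q_p$-basis of the span of
$\delta(A(K_d))$ to a basis of $H^1(Y'_s,V)$. The dual basis consists
of rational forms.

For continuity, choose a finite-dimensional complement to the exact
forms. By Baire's theorem and the open mapping theorem, every section
on a given strict neighborhood is the sum of an exact form on one fixed
smaller neighborhood and an element of the complement, with norms
bounded by a constant times that of the section.
\end{proof}

\subsection{A period matrix}\label{ss:period}
If $u^Q\eta\,dt/t$ is exact on $Y'_s$, then projecting to an eigenspace
of $\mu_{p^n}$ shows that $\eta$ is in the image of $\theta+\beta$ on
$Y_s$. By the last two lemmas, we can therefore choose rational forms
$\lambda_1,\dots,\lambda_r$ on affinoids $Y'_{s_1},\dots,Y'_{s_r}$ such
that the matrix
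$$\Pi(x)=\Bigl(\lambda_i\bigl(u^Qt_{s_i}^x\,e_j(\beta+x)\,dt/t\bigr)
\Bigr)_{i,j}$$
is invertible at $x=0$. Its entries lie in the ring $\O$ of power
series which converge for $|x|\le9$.

For $x=j/Q$, put $a=Q+p^nj$, so that $a/d=\beta+x$. On $Y'_s$ we have
\begin{equation}\label{eq:ua}
u^a=\vartheta_s^j\pi^{n_sx}u^Qt_s^x.
\end{equation}
So $\Pi(x)$ represents a well-defined linear map on $H(\beta+x)$, and
$$\diag(\omega_{s_i}\pi^{n_{s_i}})\,\Pi(x+1)=\Pi(x)\,\Sigma(\beta+x).$$
This holds for infinitely many $x$, hence identically. As $|\beta|>9$,
the matrix $\Sigma(\beta+x)$ is invertible on the whole disc. The
finite set of zeroes of $\det\Pi$ is thus stable under $x\mapsto x+1$,
and so it is empty. Therefore $\Pi\in GL_r(\O)$.

For primitive $x$, put
$v(x)=\diag(\pi^{n_{s_i}x})\Pi(x)\eta_{\beta+x}$, which is non-zero. By
\eqref{eq:ua}, its $i$-th coordinate is
$$\vartheta_{s_i}^{-j}\sum_{\gamma\in\mu_d}\gamma^{-a}
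\lambda_i(\delta(\gamma^*P)).$$
We have $w(\gamma^{Q+p^nj})=\gamma^{Q+p^nqj}$, and the $\lambda_i$ are
rational. Hence
\begin{equation}\label{eq:w}
w\,v(x)=v(qx).
\end{equation}

\subsection{Functions of bounded complexity}
We say that $f\in\O$ has {\it complexity at most $s$\/} if $f=\ell Gv$,
where
\begin{itemize}
\item $v$ is a constant column and $\ell$ is a row of polynomials of
degree at most $s$;
\item $G$ is an invertible matrix over $\O$ of size at most $s$;
\item $G(x+1)C=\Gamma(x)G(x)$, where $C=\diag(c_i)$ is constant and
invertible and $\Gamma$ is a matrix of rational functions whose
numerators and common denominator have degree at most $s$.
\end{itemize}
No bound is imposed on the size of any coefficient. Direct sums and
tensor products show that sums and products preserve bounded
complexity. So do the substitution $x\mapsto qx$ and the action of $w$
on coefficients.

\begin{prop}\label{prop:zeros}
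A non-zero function of complexity at most $s$ has a number of zeroes in
$|x|\le1$ which is bounded in terms of $s$.
\end{prop}

\begin{proof}
Take one copy of the system for each index $i$, divide $C$ and $\Gamma$
by $c_i$ in that copy, and form the direct sum. In this way we may
assume that $v$ is supported on indices with $c_i=1$.

Let $\KK$ be the fraction field of $\O$, with the Gauss norm $|\ |_9$.
Let $\sigma$ be the shift $x\mapsto x+1$ and put $\Delta=\sigma-1$.
Then $|\Delta y|_9\le|y|_9/9$ for $y\in\KK$. So the norm
$$\Bigl\|\sum b_j\Delta^j\Bigr\|=\max_j|b_j|_9\,9^{-j}$$
on the twisted polynomial ring $\KK[\sigma]$ is submultiplicative. This
ring acts on formal products $c^xy$ by $\sigma(c^xy)=c^x\,c\,\sigma y$.
Put $\phi_i=c_i^x(\ell G)_i$ and $I=\{i:|c_i-1|\le1/9\}$.

The left ideal annihilating any set of the $\phi_i$ is generated by a
product of factors $\sigma-c_i\sigma y/y$, with at most one factor for
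each $i$ in the set. Indeed, suppose that $\LL$ is a generator for a
subset and that $\LL\phi_i=c_i^xy\ne0$. Then $(\sigma-c_i\sigma
y/y)\LL$ is a generator for the subset with $\phi_i$ added. Let $\LL_1$
and $\LL_2$ be these generators for $I$ and for its complement, and let
$m_1$ and $m_2$ be their degrees.

Each factor of $\LL_1$ has norm $1/9$. So taking remainders modulo
$\KK[\sigma]\LL_1$ does not increase norms. Each factor of $\LL_2$ is
$1-c_i$ plus an operator of smaller norm. After scaling we may thus
assume $\|\LL_2-1\|<1$. It follows that on operators $X$ of degree less
than $m_1$, the map $X\mapsto X\LL_2\bmod\KK[\sigma]\LL_1$ is a linear
isometry, and hence a bijection. This has two consequences, with
$m=m_1+m_2$.
\begin{itemize}
\item[(a)] No non-zero operator of degree less than $m$ kills all the
$\phi_i$.
\item[(b)] For each $j\ge0$ there is an operator
$\sum_{i<m}b_{j,i}\Delta^i$ of norm at most $9^{-j}$ which agrees with
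$\Delta^j$ on the $\phi$'s indexed by $I$ and kills the others.
\end{itemize}

Define rows $\ell_0=\ell$ and $\ell_{j+1}=(\sigma\ell_j)\Gamma-\ell_j$,
so that $\Delta^j\phi_i=c_i^x(\ell_jG)_i$. Their entries are rational
functions lying in $\O$. By (a), the rows $\ell_0,\dots,\ell_{m-1}$
have a non-zero $m\times m$ minor $\kappa$. It is a rational function
of bounded degree without poles in the disc. So
$|\kappa|_9\le C_1|\kappa|_1$, where $C_1$, like $C_2$ below, depends
only on $s$.

By (b), the row $\sum_ib_{j,i}\ell_iG$ has entries in $\O$. Since $G$
is invertible over $\O$, Cramer's rule gives $\kappa b_{j,i}\in\O$.
Therefore
$$|\kappa b_{j,i}|_1\le|\kappa b_{j,i}|_9\le C_1\,9^{i-j}|\kappa|_1.$$
Now $\Delta^jf=\sum_ib_{j,i}\Delta^if$, and so $|\Delta^jf|_1\le
C_2\,9^{-j}|f|_1$. Since $|\binom xj|_3\le6^j$, the series
$\sum_j\Delta^jf(0)\binom xj$ converges for $|x|\le3$. It agrees with
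$f$ on the positive integers, hence everywhere. Thus $|f|_3\le
C_2|f|_1$, and $f$ has at most $\log_3C_2$ zeroes in $|x|\le1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key} for $p\mid d$}
Take $v(x)$ as in Subsection~\ref{ss:period}, and put
$$\Xi_{i,m}(x)=w^{-i}\bigl(\Lambda_m(\beta+q^ix)\Pi(q^ix)^{-1}\bigr)
\diag(\pi^{-n_{s_j}q^ix}).$$
Then (1) follows from \eqref{eq:w}. The entries of the first factor
have bounded complexity. So each minor is a sum of a bounded number of
terms $\pi^{sx}f_s(x)$ with $f_s$ of bounded complexity.

By Proposition~\ref{prop:zeros}, each non-zero $f_s$ has fewer than $J$
zeroes in $|x|\le1$, for a bounded $J$. A ball meeting $Z_0$ contains
$J$ disjoint balls meeting $Z_0$, by Lemma~\ref{lemma:count}. One of
the corresponding discs in $\C_p$ contains no zero of $f_s$, and
$|f_s|$ is constant there. So the $f_s$ lie in a controlled set. A
finite union of controlled sets is controlled, and this completes the
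proof of Proposition~\ref{prop:key}. \qed

\section{A uniform rank formula}\label{s:main}

\begin{thm}\label{thm:av}
For every integer $N$ and every infinite set of primes $\PP$ there is
an integer $M$ with the following property. Let $k$ be a field of local
degree at most $N$, for example a number field of degree at most $N$.
Let $A$ be an abelian variety over $k(t)$ of dimension at most $N$,
with at most $N$ places of bad reduction over $\kbar$. Then for all
$d\ge1$,
$$\rk MW(A/K_d)=\rk MW(A/K_{\gcd(d,M)}).$$
In particular, these ranks are bounded in terms of $N$ and $\PP$.
\end{thm}

\begin{proof}
By Subsection~\ref{ss:red}, it suffices to bound the new levels $d$ in
a family as in Section~\ref{s:fam}. We show that $Q$, the part of $d$
prime to $p$, is bounded. Applying this to two different primes of
$\PP$ then bounds $d$.

Suppose that $d$ is a new level with $Q$ large, and apply
Proposition~\ref{prop:key}. A bounded number of functions $f_s$ occur
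in the minors. Apply the definition of a controlled set to each in
turn. We find a ball $B$ meeting $Z_0$, from a finite list independent
of $\tau$ and $d$, such that all the $|f_s|$ are constant on $Z_0\cap
B$.

Let $X$ be the set of primitive $x\in Z_0\cap B$, with two kinds of
points removed:
\begin{itemize}
\item those at which two non-zero terms $\pi^{sx}f_s(x)$ of one minor
have the same absolute value, which happens for at most one $x$ for
each pair of terms;
\item those for which $\alpha_i-m$ is exceptional for some $i$ and $m$
in the range of the proposition.
\end{itemize}
We have removed a bounded number of points. By Lemma~\ref{lemma:count},
for large $Q$ the set $X$ meets every subinterval of $[0,2]$ of length
$q^{-i_0-\rt}$. Each minor vanishes either everywhere or nowhere on
$X$. So every matrix obtained by stacking some of the $\Xi_{i,m}(x)$
has constant rank on $X$.

Call a sequence of integers $\mathbf{m}=(m_{i_0},\dots,m_i)$, with
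$i\le i_0+\rt$, {\it nested\/} if $m_{i_0}=1$ and the real intervals
$$I_j=\{x\in\R : m_j<\beta+q^jx<m_j+1\}$$
decrease. Then $I_j\subset[0,2]$ and $0\le m_j<2q^{\rt}$. Let
$\nu(\mathbf{m})$ be the dimension of the common kernel of the
$\Xi_{j,m_j}(x)$, which does not depend on $x\in X$. For $x\in X\cap
I_i$ this kernel contains $v(x)$, by Proposition~\ref{prop:hodge}(1).
Thus $1\le\nu(\mathbf{m})\le\rt$.

Choose a nested sequence $\mathbf{m}$ of maximal length among those for
which $\nu$ drops at every step. Then $i<i_0+\rt$. The sequence has
nested extensions by at least $q-1\ge r+1$ consecutive integers $m$,
and none of these lowers $\nu$. So each such $\Xi_{i+1,m}(x)$ vanishes
on the common kernel attached to $\mathbf{m}$, for every $x\in X$.

Take $x\in X\cap I_i$. Then $\Xi_{i+1,m}(x)v(x)=0$, that is,
$\eta_{\alpha_{i+1}}\in F_m(\alpha_{i+1})$, for $r+1$ consecutive
values of $m$. By Lemma~\ref{lemma:shift} this holds for all $m\in\Z$,
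contrary to Proposition~\ref{prop:hodge}(2).

The new levels are therefore bounded, and we let $M$ be a common
multiple of them. The last assertion follows from the Ogg-Shafarevich
bound for the rank over $K_M$.
\end{proof}

\subsection{Berger's construction}
Let $\CC$ and $\DD$ be smooth, proper, geometrically irreducible curves
over $k$, with non-constant rational functions $f$ and $g$. Assume that
the multiplicities of all the zeroes and poles of $f$ and $g$ together
have greatest common divisor $1$. In characteristic zero this is the
hypothesis of \cite[4.1]{U}. The zeroes and poles need not be rational
over $k$. Let $J$ be the Jacobian of the smooth proper model of
$f-tg=0$, and put
$$\rho(d)=\rk\Hom_{\kbar}(J_{\CC_d},J_{\DD_d})^{\mu_d}.$$
The Jacobian of a disconnected curve means the product of the Jacobians
of its components. Since $\mu_d$ permutes the components of
$\CC_d\times\DD_d$ transitively, $\rho(d)$ is the first term of
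\cite[Thm.~6.4]{U}. That theorem reads
\begin{equation}\label{eq:ulmer}
\rk MW(J/K_d)=\rho(d)-c_1(d)+c_2(d).
\end{equation}
Here $c_1(d)=d\,c_1(1)$, and $c_2(d)$ depends only on the greatest
common divisors of $d$ with the multiplicities \cite[6.3]{U}.

\begin{thm}\label{thm:main}
For every $N$ and $\PP$ there is an integer $M$ with the following
property. Suppose that the local degree of $k$, the genera of $\CC$ and
$\DD$, and the degrees of $f$ and $g$ are at most $N$. Let $d\ge1$ and
put $d_0=\gcd(d,M)$. Then
$$\rk MW(J/K_d)=\rho(d_0)-c_1(d_0)+c_2(d_0)$$
and
$$\rho(d)=\rho(d_0)+c_1(1)(d-d_0).$$
If $d\nmid M$, the new parts of the two Jacobians satisfy
$$\rk\Hom_{\kbar}(J_{\CC_d}^{\rm new},J_{\DD_d}^{\rm new})^{\mu_d}
=c_1(1)\varphi(d).$$
\end{thm}

\begin{proof}
The dimension of $J$ is bounded in terms of $N$, by
\cite[Thm.~4.2]{U}. By the Jacobian criterion and \cite[4.4]{U}, a bad
place other than $0$ and $\infty$ is the quotient of a critical value
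of $f$ by a critical value of $g$. So the number of bad places is
bounded too. Take $M$ from Theorem~\ref{thm:av} and multiply it by
$N!$, so that $c_2(d)=c_2(d_0)$. The first two formulas now follow from
\eqref{eq:ulmer}.

Equivariant homomorphisms respect the decomposition of the Jacobians
into new parts. So the left side of the last formula is the M\"obius
transform of $\rho$. The transform of $d$ is $\varphi(d)$, and the
transform of a function of $\gcd(d,M)$ vanishes for $d\nmid M$.
\end{proof}

\begin{rems}\mbox{}
\begin{enumerate}
\item Both theorems apply to any finitely generated field, with one $M$
for all of its extensions of bounded degree. They also apply to the
compositum of all number fields of a given degree, because $\Q_p$ has a
bounded number of extensions of that degree as $p$ varies.
\item The proof gives no value for $M$, since it relies on
Lemma~\ref{lemma:bautin} and on noetherian induction.
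\item One expects $M$ to be independent of $k$, so that the theorems
would hold over $\C$. We do not prove this. Our argument needs $\tau$
to lie in finitely many closed polydiscs strictly inside the residue
polydiscs, and this fails over fields of unbounded local degree.
\end{enumerate}
\end{rems}

\section{An example}

\subsection{Data}
As in \cite[\S9]{U}, let $\CC=\DD=\P^1$ and
$$f(x)=x(x-1)(x-a),\qquad g(y)=y(y-1)(y-a),$$
where $a\in\C$ is not $0$, $\pm1$, $2^{\pm1}$, or a primitive sixth
root of unity. Then $J$ is an elliptic curve and $c_1(d)=d$. Let
$A_{d,a}$ be the new part of the Jacobian of $z^d=f(x)$. For twelve
values of $d$, the largest being $24$, Ulmer shows that
$\rk\en(A_{d,a})^{\mu_d}\ge2\varphi(d)$ for a dense set of $a$
\cite[Thm.~9.5]{U}. He expects the rank to be $\varphi(d)$ for all $a$
once $d$ is large.

\begin{thm}
For every $N$ there is an integer $M$ such that
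$$\rk\en(A_{d,a})^{\mu_d}=\varphi(d)$$
whenever $d\nmid M$ and $a$ is transcendental or algebraic of degree at
most $N$. For these $a$, the rank of $J(\C(t^{1/d}))$ is bounded
independently of $a$ and $d$.
\end{thm}

\begin{proof}
The field $\Q(a)$ has local degree at most $N$ for the set of all
primes, so Theorem~\ref{thm:main} applies with $c_1(1)=1$. The trace of
$J$ is zero at every level \cite[5.6]{U}, so the bound on the rank
follows from Theorem~\ref{thm:av}.
\end{proof}

Thus this family could give elliptic curves of unbounded rank over
$\C(t)$ only at algebraic values of $a$ whose degrees tend to infinity.

\begin{thebibliography}{De71}

\bibitem[AK]{AK} D.~Abramovich and K.~Karu, \emph{Weak semistable
reduction in characteristic 0}, Invent. Math. \textbf{139} (2000).

\bibitem[Be08]{Be08} L.~Berger, \emph{Towers of surfaces dominated by
products of curves and elliptic curves of large rank over function
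fields}, J. Number Theory \textbf{128} (2008).

\bibitem[Be11]{Be11} L.~Berger, \emph{Elliptic curves with bounded
ranks in function field towers}, arXiv:1105.6083.

\bibitem[Ca]{Ca} J.~W.~S.~Cassels, \emph{An embedding theorem for
fields}, Bull. Austral. Math. Soc. \textbf{14} (1976).

\bibitem[CM]{CM} R.~Coleman and W.~McCallum, \emph{Stable reduction of
Fermat curves and Jacobi sum Hecke characters}, J. Reine Angew. Math.
\textbf{385} (1988).

\bibitem[CN]{CN} P.~Colmez and W.~Nizio\l, \emph{On $p$-adic comparison
theorems for rigid analytic varieties, I}, M\"unster J. Math.
\textbf{13} (2020); arXiv:1905.04721.

\bibitem[De70]{De70} P.~Deligne, \emph{\'Equations diff\'erentielles \`a
points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer,
1970.

\bibitem[De71]{De71} P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ.
Math. IH\'ES \textbf{40} (1971).

\bibitem[DT]{DT} P.~Dolce and F.~Tropeano, \emph{Mordell-Weil groups
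over unramified abelian extensions of function fields},
arXiv:2612.22835.

\bibitem[Dw]{Dw} B.~Dwork, \emph{On the Boyarsky principle}, Amer. J.
Math. \textbf{105} (1983).

\bibitem[DR]{DR} B.~Dwork and P.~Robba, \emph{Effective $p$-adic bounds
for solutions of homogeneous linear differential equations}, Trans.
Amer. Math. Soc. \textbf{259} (1980).

\bibitem[El]{El} J.~S.~Ellenberg, \emph{Selmer groups and Mordell-Weil
groups of elliptic curves over towers of function fields}, Compos.
Math. \textbf{142} (2006).

\bibitem[Fa]{Fa} G.~Faltings, \emph{Arakelov's theorem for abelian
varieties}, Invent. Math. \textbf{73} (1983).

\bibitem[FC]{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of
abelian varieties}, Springer, 1990.

\bibitem[HK]{HK} O.~Hyodo and K.~Kato, \emph{Semi-stable reduction and
crystalline cohomology with logarithmic poles}, Ast\'erisque
\textbf{223} (1994).

\bibitem[Ka]{Ka} K.~Kato, \emph{Logarithmic structures of
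Fontaine-Illusie}, in Algebraic analysis, geometry, and number theory,
Johns Hopkins Univ. Press, 1989.

\bibitem[Kz]{Kz} N.~M.~Katz, \emph{The regularity theorem in algebraic
geometry}, Actes du Congr\`es International des Math\'ematiciens (Nice,
1970), vol.~1.

\bibitem[Ke]{Ke} K.~S.~Kedlaya, \emph{$p$-adic differential equations},
Cambridge Univ. Press, 2010.

\bibitem[Ma]{Ma} Yu.~I.~Manin, \emph{Rational points on algebraic
curves over function fields}, Izv. Akad. Nauk SSSR Ser. Mat.
\textbf{27} (1963).

\bibitem[Ni]{Ni} W.~Nizio\l, \emph{Toric singularities: log-blow-ups
and global resolutions}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem[U]{U} D.~Ulmer, \emph{On Mordell-Weil groups of Jacobians over
function fields}, J. Inst. Math. Jussieu \textbf{12} (2013), 1--29.

\bibitem[UZ]{UZ} D.~Ulmer and Yu.~G.~Zarhin, \emph{Ranks of Jacobians
in towers of function fields}, Math. Res. Lett. \textbf{17} (2010),
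637--645.

\bibitem[Z]{Z} S.~Zucker, \emph{Hodge theory with degenerating
coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math.
\textbf{109} (1979), 415--476.

\end{thebibliography}
\end{document}
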